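\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,mathtools}
\usepackage{hyperref}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\begin{document}

\title[Exponential Sums over Subgroups and Modular Inverses]{Exponential Sums over Multiplicative Subgroups and Sparse Equidistribution of Modular Inverses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
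We prove an inverse theorem for exponential sums over an arbitrary group of units $G$ in a finite ring $R$ of bounded rank: an additive character has small mean on $G$ unless it is constant on a coset of a subgroup of index at most $|R|^{C/\log\log|R|}$. The index bound is optimal apart from the value of $C$, even for $R=\Z/q\Z$. As an application, we settle a conjecture of Humphries on the distribution of the points $(d/q,\overline{d}/q)$ as $d$ runs over a coset of a subgroup of order $q^{\delta}$. The conjecture is false for square moduli, true for squarefree moduli, and true for all moduli after a simple correction.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sparse Equidistribution}

Let $H_q$ be a subgroup of $(\Z/q\Z)^{\times}$ and let $aH_q$ be one of its cosets. We write $\mu_{aH_q}$ for the uniform probability measure on
\[\left\{\left(\frac{d}{q},\frac{\overline{d}}{q}\right)\in\T^2 : d\in aH_q\right\},\]
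where $d\overline{d}\equiv1\pmod q$. Its ball discrepancy $D(\mu_{aH_q})$ is the supremum of $|\mu_{aH_q}(B)-\vol(B)|$ over balls $B$ of radius less than $1/2$.

Humphries \cite{Hum22} showed that these measures equidistribute along cubefree $q$ if $|H_q|\gg q^{1/2+\delta}$, and, by means of \cite{Bou05a}, along prime $q$ if $|H_q|\gg q^{\delta}$. By analogy with a conjecture of Michel and Venkatesh on Heegner points, he conjectured that $|H_q|\gg q^{\delta}$ suffices for every $q$, while cautioning that moduli divisible by cubes might behave differently.

We resolve this problem. The relevant quantity turns out to be the size of $H_q$ modulo
\[q^{\flat}\coloneqq\prod_{p^v\parallel q}p^{\lceil v/2\rceil}.\]

\begin{theorem}
\label{thm:sparse}
There is an absolute constant $C$ such that the following hold for all $q\geq3$ and all cosets $aH_q$, with absolute implied constants.
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
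\item If $0<\delta\leq1$ and $H_q$ occupies at least $q^{\delta}$ residue classes modulo $q^{\flat}$, then
\[D(\mu_{aH_q})\ll q^{-\exp(-C/\delta)}.\]
\item In particular, $D(\mu_{aH_q})\ll\exp(-\sqrt{\log q})$ if $q$ is squarefree and $|H_q|\geq q^{2C/\log\log q}$, or if $q$ is arbitrary and $|H_q|\geq q^{1/2+2C/\log\log q}$.
\end{enumerate}
\end{theorem}

Neither the exponent $1/2$ nor the scale $1/\log\log q$ can be improved.

\begin{theorem}
\label{thm:sharp}
\leavevmode
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
\item For every $q$, the subgroup $H_q=\{d\equiv1\pmod{q^{\flat}}\}$ gives a measure $\mu_{H_q}$ supported on the line $x_1+x_2=2/q$. If $q$ is a square, then $|H_q|=\sqrt q$.
\item There is a sequence of squarefree $q\to\infty$ and cosets $aH_q$ such that
\[|H_q|=q^{\frac{\log6+o(1)}{\log\log q}}\qquad\text{and}\qquad\frac{1}{|H_q|}\sum_{d\in aH_q}e\left(\frac dq\right)\to1.\]
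\end{enumerate}
\end{theorem}

Thus the conjecture as originally stated already fails for squares of primes.

\subsection{Exponential Sums over Subgroups}

Theorem \ref{thm:sparse} follows from a general statement, which is our main result. The \emph{rank} of a finite ring is the least number of generators of its additive group.

\begin{theorem}
\label{thm:main}
For each $r\geq1$ there is a constant $C=C(r)$ with the following property. Let $R$ be a ring of rank at most $r$ with at most $N$ elements, let $G$ be a subgroup of $R^{\times}$, let $\psi$ be an additive character of $R$, and let $0<\delta\leq1$. Then either
\begin{equation}
\label{eq:main}
\Biggl|\frac{1}{|G|}\sum_{g\in G}\psi(g)\Biggr|\leq2N^{-\exp(-C/\delta)},
\end{equation}
or $\psi$ is constant on a coset of a subgroup of $G$ of index at most $N^{\delta}$.
\end{theorem}

Nothing is assumed about $G$, about the subrings and zero divisors of $R$, or about the factorisation of $|R|$. The ring need not be commutative, so the theorem applies to every subgroup of $\GL_k(\Z/q\Z)$ for fixed $k$. For $\delta=2C/\log\log N$, the right-hand side of \eqref{eq:main} is $2\exp(-\sqrt{\log N})$. Theorem \ref{thm:sharp} (2) shows that there may be no cancellation at all when $\delta=1/\log\log N$.

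The prototype for Theorem \ref{thm:main} is the estimate of Bourgain, Glibichuk, and Konyagin \cite{BGK06} for subgroups of $\F_p^{\times}$ of order $p^{\delta}$, which Bourgain \cite{Bou09} extended to order $p^{C/\log\log p}$. For fixed $\delta$, the ring $\Z/q\Z$ was treated by Bourgain and Chang \cite{BC06} when $q$ has few prime factors, and by Bourgain \cite{Bou05b} for all $q$; see also \cite{Bou08}. The rings $\F_p^r$ are the subject of \cite{Bou05a}, and \cite{Bou07} gives bounds in finite commutative rings under nonconcentration hypotheses on the subgroup. More recently, Tang and Zhang \cite{TZ23}, building on work of Salehi Golsefidy \cite{SG20}, proved character sum estimates modulo powers of a prime ideal in a number field, and bounded generation modulo general ideals. Finite fields of unbounded degree, which are studied in \cite{BG11}, lie outside the scope of Theorem \ref{thm:main}.

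\subsection{Gauss Periods, Sparse Polynomials, and Linear Recurrences}

We record three further special cases, each valid for every modulus.

\begin{corollary}
\label{cor:special}
Let $0<\delta\leq1$ and $\eta=\exp(-C/\delta)$, where $C$ is sufficiently large in terms of $r$, and let $H$ be a subgroup of $(\Z/q\Z)^{\times}$.
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
\item If $|H|>q^{\delta}$ and $(a,q)=1$, then $|\sum_{h\in H}e(ah/q)|\leq2|H|q^{-\eta}$.
\item Let $f(x)=a_1x^{k_1}+\cdots+a_rx^{k_r}$ with arbitrary integers $a_j,k_j$. Then $|\sum_{h\in H}e(f(h)/q)|\leq2|H|q^{-\eta}$, unless $f$ is constant modulo $q$ on a coset of a subgroup of $H$ of index at most $q^{\delta}$.
\item Let $(x_j)$ be a sequence in $\Z/q\Z$ of period $P$ satisfying $x_{j+r}=c_{r-1}x_{j+r-1}+\cdots+c_0x_j$ with $(c_0,q)=1$. Then $|\sum_{j=1}^{P}e(x_j/q)|\leq2Pq^{-\eta}$, unless $x_j$ is constant along an infinite arithmetic progression with common difference at most $q^{\delta}$.
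\end{enumerate}
\end{corollary}

Part (1) lowers the threshold in \cite{Bou05b} from $q^{\delta}$ to $q^{C/\log\log q}$, which is its true order for general moduli. We make no claim that this threshold is optimal for primes, and we do not determine the best value of $C$.

\subsection{Method}

The outer framework is the familiar one of $L^2$-flattening followed by a bilinear estimate \cite{BGK06,BG08}. The difficulty is to prove flattening with polynomial losses when $R$ has many ideals, which we do in Proposition \ref{prop:flat}.

A set that is almost closed under addition and under multiplication by $G$ is examined along a chain of ideals using the entropy inequality of Green, Manners, and Tao \cite{GMT25}; entropy along such chains also appears in \cite{Bou08,SG20}. A sum-product lemma in each residue field shows that the set is essentially the graph of an approximate homomorphism. Invariance under $G$ then forces every additive defect of this map to vanish at most primes. At a typical prime, the map is therefore additive with probability close to $1$, and the linearity test of Blum, Luby, and Rubinfeld \cite{BLR93} turns it into a true homomorphism.

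The commutative case of Theorem \ref{thm:main}, which suffices for Theorem \ref{thm:sparse} and Corollary \ref{cor:special}, is proved in Section \ref{sec:proofs}. The general case is deduced from it in Section \ref{sec:general}.

\section{Tools}

Rings are finite and have an identity. We write $R=\prod_pR_p$ for the decomposition into rings of prime power order, and $x_p$ for the components of $x\in R$. Passing to a subring or a quotient does not increase the rank. Given weights $w_p\geq0$ and a set of primes $T$, we put $w(T)\coloneqq\sum_{p\in T}w_p$. We use the divisor bound in the form
\begin{equation}
\label{eq:divisor}
2^{\omega(k)}\leq\tau(k)\leq\exp\bigl(e^{O(1/\theta)}\bigr)k^{\theta}\qquad(0<\theta\leq1).
\end{equation}
Implied constants are absolute until the proof of Theorem \ref{thm:main}, where they may depend on $r$.

Let $\HH$ denote Shannon entropy, and let $U_B$ be a uniform random variable on a set $B$. The Ruzsa distance between random variables in a finite abelian group is
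\[\dd[X;Y]\coloneqq\HH(X'-Y')-\tfrac12\HH(X)-\tfrac12\HH(Y),\]
where $X',Y'$ are independent copies of $X,Y$. It is nonnegative, symmetric, and unchanged by translating either variable, and it obeys the triangle inequality \cite{GMT25}. We also have
\begin{equation}
\label{eq:entropy}
|\HH(X)-\HH(Y)|\leq2\dd[X;Y],\qquad\HH(Y\bmod L)\leq2\dd[Y;U_L]
\end{equation}
for every subgroup $L$; the latter holds as $\HH(Y-U_L)=\HH(Y\bmod L)+\log|L|\geq\HH(Y)$. We quote three results.

\begin{lemma}
\label{lem:quoted}
The following hold in any finite abelian group.
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
\item Let $K\geq2$, and let $\nu$ be a symmetric probability measure with $\|\nu*\nu\|_2\geq\|\nu\|_2/K$. There is a nonempty set $B$ with $|B-B|\leq K^{O(1)}|B|$, $|B|\leq K^{O(1)}\|\nu\|_2^{-2}$, and $\nu(b)\geq K^{-O(1)}/|B|$ for all $b\in B$.
\item For any $Y$ there is a nonempty set $B$ with $\dd[Y;U_B]\leq6\dd[Y;Y]+\log2$ and $|B-B|\leq4e^{12\dd[Y;Y]}|B|$.
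\item If $\pi$ is a homomorphism and $x,y$ are independent copies of $\pi X,\pi Y$, then
\[\dd[X;Y]\geq\dd[\pi X;\pi Y]+\E_{x,y}\,\dd[(X\mid\pi X=x);(Y\mid\pi Y=y)].\]
\end{enumerate}
\end{lemma}

Parts (2) and (3) are \cite[Propositions 1.2 and 1.4]{GMT25}. Part (1) is the weighted Balog--Szemer\'edi--Gowers theorem \cite[Lemma 1.4.1]{Tao15}. That lemma gives a set $B_0$ with the first two properties and with $\nu(B_0)\geq K^{-O(1)}$. We retain the points of mass at least $\nu(B_0)/(2|B_0|)$, of which there are at least $K^{-O(1)}|B_0|$ by Cauchy--Schwarz.

Now let $K\geq2$, and let $B$ be a nonempty subset of a commutative ring with $|B-B|\leq K^{O(1)}|B|$. We write $\NN(Z)$ for the least number of translates of $B-B$ that cover $Z$, and we call a ring element $u$ \emph{tame} if $\NN(uB)\leq K^{O(1)}$. This notion, like several below, involves an unspecified constant. Its closure properties are only ever applied a bounded number of times in succession, so all such constants remain absolute.

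\begin{lemma}
\label{lem:cover}
\leavevmode
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
\item We have $\NN(Z\pm Z')\leq K^{O(1)}\NN(Z)\NN(Z')$, and $\NN(uZ)\leq K^{O(1)}\NN(Z)$ for tame $u$.
\item Sums, differences, and products of tame elements are tame, as are inverses of tame units. A unit $u$ is tame if $|uB\cap(x+B)|\geq K^{-O(1)}|B|$ for some $x$.
\item If $\pi$ is an additive homomorphism and $B'\subset B$ has $|B'|\geq K^{-O(1)}|B|$, then $\log|\pi(B')|$, $\log|\pi(3B-2B)|$, and $\HH(\pi U_B)$ differ by $O(\log K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Pl\"unnecke--Ruzsa inequality $|jB-kB|\leq K^{O(j+k)}|B|$ and Ruzsa's lemma that $Z$ is covered by at most $|Z+B_0|/|B_0|$ translates of $B_0-B_0$ \cite{TV06}. These give $\NN(2B-2B)\leq K^{O(1)}$, from which (1) and the assertions on sums, differences, and products follow. If $u$ is a tame unit, then $|u^{-1}B+B|=|B+uB|\leq K^{O(1)}|B|$, so $u^{-1}$ is tame. If $B_0=uB\cap(x+B)$, then $|uB+B_0|\leq|B+B|$ and $B_0-B_0\subset B-B$, which completes (2).

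Let $m$ be the size of the largest fibre of $\pi$ on $B$. Each quantity in (3) is at least $\log(|B|/m)-O(\log K)$ and at most $\log|\pi(3B-2B)|\leq\log(|4B-2B|/m)$.
\end{proof}

Our only sum-product input is the next lemma. It is an entropic form of the projection theorems of \cite{BKT04,Bou09}, and we prove it by a dichotomy of the kind used in \cite{BKT04,Tao09}.

\begin{lemma}
\label{lem:field}
There is an absolute constant $C_1$ with the following property. Let $Y$ be a random variable in a finite field $F$, let $t\geq1$, and let $E\subset F^{\times}$ satisfy $|E|\geq e^{C_1t}$ and $\dd[Y;\xi Y]\leq t$ for all $\xi\in E$. Then $\dd[Y;U_L]\leq C_1t$ for some additive subgroup $L$ with $EL\subset L$.
\end{lemma}

\begin{proof}
Put $K=e^t$. Since $\dd[Y;Y]\leq2t$, Lemma \ref{lem:quoted} (2) gives $B$ with $|B-B|\leq K^{O(1)}|B|$ and $\dd[Y;U_B]\ll t$. For $\xi\in E$ we have $\dd[U_B;\xi U_B]\ll t$, so the difference of independent copies of these variables takes some value with probability at least $K^{-O(1)}/|B|$. Thus $\xi$ is tame. We can therefore choose an integer $2\leq A\leq K^{O(1)}$ such that
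\[|2B-2B|\leq A|B|,\qquad\NN(Z-Z')\leq A\NN(Z)\NN(Z'),\qquad\NN(uZ)\leq A\NN(Z)\]
whenever $u=\xi$ or $u=(\xi-\xi')^{-1}$ with distinct $\xi,\xi'\in E$. In particular, $\NN(2B-2B)\leq A$. We take $C_1$ so large that $|E|>A^{10}$. By the pigeonhole principle, if $x_0,\ldots,x_A$ lie in one translate of $B-B$ and $\xi\in E$, then
\begin{equation}
\label{eq:pigeon}
\xi(x_i-x_j)\in2B-2B\quad\text{for one of the at most $A^2$ pairs $i<j$.}
\end{equation}

Let $L\coloneqq\{v\in F:\NN(Ev)\leq A^4\}$. We claim that $v\in L$ as soon as $\NN(E'v)<|E'|/A$ for some $E'\subset E$. Indeed, there are then distinct $\xi_0,\ldots,\xi_A\in E$ such that the points $\xi_iv$ lie in one translate of $B-B$, and \eqref{eq:pigeon} gives
\[Ev\subset\bigcup_{i<j}(\xi_i-\xi_j)^{-1}(2B-2B).\]
For $v,v'\in L$ and $\xi\in E$, we have $\NN(E(v-v'))\leq A^9$ and $\NN(E\xi v)\leq A^5$. By the claim, $L$ is a group and $EL\subset L$.

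Given $x_0,\ldots,x_A\in B$, some pair satisfies \eqref{eq:pigeon} for at least $|E|/A^2$ values of $\xi$, and then $x_i-x_j\in L$ by the claim. So $B$ meets at most $A$ cosets of $L$. In the other direction, Cauchy--Schwarz shows that each $v\in L$ satisfies $(\xi-\xi')v\in2B-2B$ for at least $|E|^2/(2A^4)$ pairs $\xi\neq\xi'$. Each pair serves at most $A|B|$ elements $v$, so $|L|\leq2A^5|B|$. Hence $\dd[U_B;U_L]\leq\log A+\frac12\log(|L|/|B|)\ll t$.
\end{proof}

\begin{lemma}[\cite{BLR93}]
\label{lem:BLR}
Let $\phi$ be a map between finite abelian groups such that $\phi(x+y)\neq\phi(x)+\phi(y)$ for fewer than $1/6$ of all pairs $(x,y)$. There is a homomorphism $\sigma$ such that, for every $x$, we have $\sigma(x)=\phi(x+y)-\phi(y)$ for more than $2/3$ of all $y$.
\end{lemma}

\begin{proof}
Fix $x$. For more than $2/3$ of the pairs $(y,y')$, both $\phi(x+y)+\phi(y')$ and $\phi(x+y')+\phi(y)$ equal $\phi(x+y+y')$. Thus $\phi(x+y)-\phi(y)$ takes some value $\sigma(x)$ for more than $2/3$ of all $y$. To see that $\sigma(x+x')=\sigma(x)+\sigma(x')$, choose $y$ that is valid for $x'$ and for $x+x'$ and such that $x'+y$ is valid for $x$.
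\end{proof}

Next we convert information about subgroups into nonconcentration on subspaces, by the standard device of intersecting translates.

\begin{lemma}
\label{lem:escape}
Let $G$ be a finite group. For each $p$ in a finite set of primes, let $w_p\geq0$ and let $G\to A_p^{\times}$ be a homomorphism, where $A_p$ is an $\F_p$-algebra of dimension at most $r+1$. Suppose that every subgroup $G'$ satisfies
\[\log[G:G']\geq w(\{p:G'\text{ does not span }A_p\}).\]
Then for any set $T$ of these primes and any proper subspaces $W_p\subset A_p$, the proportion of $g\in G$ that map into $W_p$ for all $p\in T$ is at most $2^{|T|+1}\exp(-4^{-r}w(T))$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of such $g$, and suppose that it has density $\alpha>0$. We show by induction on $k$ that $\alpha\leq2^{|T|+1}\exp(-4^{-k}w(T))$ if every $W_p$ has dimension at most $k$. When $k=0$, the set $T$ must be empty.

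For the inductive step, note that the set $\mathcal{D}$ of $g$ for which $Z\cap gZ$ has density at least $\alpha^2/2$ itself has density at least $\alpha/2$. Suppose that for some $g\in\mathcal{D}$, the primes with $gW_p\neq W_p$ have weight at least $w(T)/2$. We apply the inductive hypothesis to the subspaces $W_p\cap gW_p$ at these primes and take a square root.

Otherwise, there is a set $T'\subset T$ of weight at least $w(T)/2$ such that at least $2^{-|T|}|\mathcal{D}|$ elements stabilise $W_p$ for all $p\in T'$. Their common stabiliser $G'$ has index at most $2^{|T|+1}/\alpha$. For $z\in Z$ and $p\in T'$, it maps into the proper subspace $W_pz^{-1}$, so its index is at least $e^{w(T)/2}$.
\end{proof}

Finally, we need a crude form of Weyl's inequality. A function $f$ from an abelian group $G$ to the unit circle has \emph{degree at most $n$} if all of its $(n+1)$-fold derivatives equal $1$, where $\partial_hf(g)\coloneqq f(gh)/f(g)$. We write $G^Q$ for the subgroup of $Q$-th powers.

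\begin{lemma}
\label{lem:Weyl}
Let $f$ have degree at most $n\geq1$ on a finite abelian group $G$, and suppose that $|\E_Gf|\geq\e>0$. There is a positive integer $Q\leq(2/\e)^{e^{O(n)}}$ such that $f$ is constant on a coset of $G^Q$ and $f^Q$ is constant on $G$.
\end{lemma}

\begin{proof}
If $f$ has degree at most $k$, where $1\leq k\leq n$, then $\Phi(g_1,\ldots,g_k)\coloneqq\partial_{g_1}\cdots\partial_{g_k}f$ is a character in each variable, and $\E\Phi\geq\e^{2^k}$ by Cauchy--Schwarz. Let $Q_k$ be the order of $\Phi$. Substitute random values for $g_1,\ldots,g_{k-1}$ in turn. At each stage, the order of the remaining form is divided by exactly $a$ with probability at most $1/a$, since the new variable must lie in the kernel of a homomorphism whose image has exponent $a$. The mean over $g_k$ vanishes unless the order has fallen to $1$. Thus $\e^{2^k}\leq\tau(Q_k)^n/Q_k$, and $Q_k\leq(2/\e)^{e^{O(n)}}$ by \eqref{eq:divisor}.

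On each coset of $G^{Q_k}$, the degree of $f$ is at most $k-1$. We choose a coset on which the mean still has modulus at least $\e$, and repeat. In the end, $f$ is constant on a coset of $G^{Q'}$, where $Q'=Q_1\cdots Q_n$. If a function of degree at most $k\geq1$ is constant on such a coset, then its form $\Phi$ has order dividing $(Q')^k$, so its $(Q')^k$-th power has degree at most $k-1$. We may therefore take $Q=(Q')^{n^2}$.
\end{proof}

\section{Proofs}
\label{sec:proofs}

Throughout this section, $R$ is commutative. Let $0<\gamma\leq1/2$ and put $w_p\coloneqq\gamma\log|R_p|$. A probability measure $\nu$ on $R$ is \emph{$\gamma$-spread} if
\[\nu(\{x:x_p\in W_p\text{ for all }p\in T\})\leq2^{|T|+1}e^{-w(T)}\]
whenever $T$ is a set of primes and each $W_p$ is a coset of a proper additive subgroup of $R_p$. This property is preserved on passing to a quotient ring and on convolving with any probability measure.

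In the next two propositions, $G$ is a subgroup of $R^{\times}$ with uniform measure $\mu$, and we assume that
\begin{equation}
\label{eq:hyp}
\text{$\mu$ is $\gamma$-spread}\qquad\text{and}\qquad w_p\leq\tfrac12\log p\quad\text{for all $p$.}
\end{equation}
We write $\Omega(k)$ for the number of prime factors of $k$, counted with multiplicity.

\begin{proposition}
\label{prop:flat}
Assume \eqref{eq:hyp}, and let $K\geq\max\{2,\log|R|,e^{\Omega(|R|)}\}$. Let $\nu$ be a symmetric $\gamma$-spread probability measure on $R$ that is invariant under multiplication by $G$. If $\|\nu*\nu\|_2\geq\|\nu\|_2/K$, then $\|\nu\|_2^2\leq K^{O(1/\gamma)}/|R|$.
\end{proposition}

\begin{proof}
Put $\kappa\coloneqq\log K$, and call a set of primes \emph{light} if its weight is $O(\kappa)$. There are at most $K$ sets of primes dividing $|R|$, so the union bound gives the following.
\begin{enumerate}[leftmargin=2em]
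\item[$(*)$] Let $W_p$, for $p$ in some set of primes, be cosets of proper subgroups of $R_p$. Any set of $\mu$-measure or $\nu$-measure at least $K^{-O(1)}$ contains an $x$ for which $\{p:x_p\in W_p\}$ is light.
\end{enumerate}
Let $B$ be given by Lemma \ref{lem:quoted} (1). We must show that $\log|B|\geq\log|R|-O(\kappa/\gamma)$.

\smallskip
\emph{Step 1: multipliers.} The invariance of $\nu$ gives $\alpha\coloneqq|B|/|GB|\geq K^{-O(1)}$. By Cauchy--Schwarz,
\[\E_{g\in G}|B\cap g^{-1}B|=\sum_{x\in GB}\mu(\{g:gx\in B\})^2\geq\alpha|B|.\]
Let $S$ be the set of $g\in G$ with $|B\cap g^{-1}B|\geq\alpha|B|/2$. It contains $1$, and its elements are tame. Writing $S_b\coloneqq\{g\in S:gb\in B\}$, we have $\sum_{b\in B}|S_b|\geq\alpha|B||G|/2$. Hence $|S|\geq\alpha|G|/2$, and
\[B'\coloneqq\{b\in B:|S_b|\geq\alpha|G|/4\}\]
has at least $\alpha|B|/4$ elements. In particular, $\nu(B')\geq K^{-O(1)}$.

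Call $z\in R$ \emph{good} if $\NN(Sz)\leq K^{O(1)}$. Sums, differences, and tame multiples of good elements are good. Every $b\in B'$ is good as well. To see this, cover $G$ greedily by $O(\alpha^{-1}\log(2|G|))\leq K^{O(1)}$ sets $gS_b$. If $gS_b$ meets $S$, then $g\in SS^{-1}$ is tame, and $gS_bb\subset gB$.

\smallskip
\emph{Step 2: a chain of ideals.} Let $X\coloneqq U_B$. We construct ideals $R=I_0\supset I_1\supset\cdots\supset I_{\ell}$ whose quotients $F_i\coloneqq I_{i-1}/I_i$ are simple modules, and we put
\[\Delta_i\coloneqq\log|F_i|-\HH(X\bmod I_i\mid X\bmod I_{i-1})\geq0.\]
The primes dividing $|R|$ are treated one after another. While treating $p$, we extend the chain by steps of characteristic $p$, chosen arbitrarily. We move on to the next prime as soon as the sum of the $\Delta_i$ belonging to $p$ exceeds $w_p$; in this case, we call $p$ \emph{deficient} and its last index \emph{final}. If this never happens, we move on when the $p$-component of the ideal reaches $0$. Note that $\ell\leq\kappa$.

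We identify $F_i$ with a residue field of $R$, and write $g_i$ for the residue of $g$. Let $Y_{i,y}$ be $X\bmod I_i$ conditioned on $X\bmod I_{i-1}=y$, translated so as to lie in $F_i$. Below, $y$ and $y'$ are independent copies of $X\bmod I_{i-1}$. For $g\in S$, repeated use of Lemma \ref{lem:quoted} (3) gives
\[\sum_i\E_{y,y'}\,\dd[Y_{i,y};g_iY_{i,y'}]\leq\dd[X;gX]\leq\log\frac{|B-gB|}{|B|}\ll\kappa.\]
By the case $g=1$, we can choose $Y_i$ among the $Y_{i,y}$ so that $\sum_i\E_y\dd[Y_i;Y_{i,y}]\ll\kappa$. The triangle inequality then gives $\sum_i\dd[Y_i;g_iY_i]\ll\kappa$ for all $g\in S$.

The positive integers $t_i\coloneqq1+\lfloor\dd[Y_i;g_iY_i]\rfloor$ have sum $O(\kappa)$, so there are $K^{O(1)}$ possibilities for the vector $(t_i)$. It is therefore constant on a set $S'\subset S$ with $\mu(S')\geq K^{-O(1)}$. We say that $i$ is \emph{of the first kind} if $S'$ has fewer than $e^{C_1t_i}$ residues in $F_i$, and \emph{of the second kind} otherwise. In the second case, Lemma \ref{lem:field} provides an $S'$-stable subgroup $L_i\subset F_i$ such that the numbers $\e_i\coloneqq\E_y\dd[Y_{i,y};U_{L_i}]$ satisfy
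\[\sum_i\e_i\ll\kappa.\]
Having fixed these data, we shrink $S'$ by a further factor $K^{O(1)}$ so that $g_i$ is constant on $S'$ for every $i$ of the first kind.

Let $T_0$ be the set of primes that have an index of the first kind, or an index of the second kind with $L_i\neq0,F_i$. At each such prime, $S'$ lies in a coset of a proper subgroup of $R_p$: either a maximal ideal, or $\{x:xL_i\subset L_i\}$. So $T_0$ is light by $(*)$.

Let $i$ belong to a prime $p\notin T_0$. If $L_i=F_i$, then $\Delta_i\leq2\e_i$ by \eqref{eq:entropy}. If $L_i=0$ and $i$ is not final, then $\Delta_i\leq w_p\leq\frac12\log|F_i|$, so that $\Delta_i\leq\log|F_i|-\Delta_i\leq2\e_i$. For a prime $p\in T_0$, the indices that are not final contribute at most $w_p$ in total. Hence
\begin{equation}
\label{eq:nonfinal}
\sum_{i\text{ not final}}\Delta_i\ll\kappa.
\end{equation}
It follows also that the deficient primes outside $T_0$ whose final index has $L_i=F_i$ form a light set. Let $T$ consist of the remaining deficient primes outside $T_0$, whose final index has $L_i=0$. \emph{It suffices to prove that $T$ is light.} Indeed, the set of all deficient primes is then light, and the chain rule together with \eqref{eq:nonfinal} yields
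\[\log|B|=\HH(X)\geq\sum_{p\text{ not deficient}}\log|R_p|-O(\kappa)=\log|R|-O(\kappa/\gamma).\]

\smallskip
\emph{Step 3: the set $B$ is almost a graph.} Let $\pi:R\to M\coloneqq R/I_{\ell}$ be the projection. If $i$ is the final index of $p$, then $F_i$ is a minimal ideal of $M_p$. We let $V_p\coloneqq F_i$ if $i$ is of the first kind. If $i$ is of the second kind, we let $V_p$ be a complement of $L_i$ in $F_i$, as a vector space over the subfield generated by the residues of $S'$. For primes that are not deficient, we let $V_p\coloneqq0$. Then $V\coloneqq\bigoplus_pV_p$ is stable under $S'$, and $V_p=F_i$ for $p\in T$. Write $V=V'\oplus V''$ according as the final index is of the first or second kind.

For a final index of the second kind, $Y_{i,y}$ is determined by its classes modulo $V_p$ and modulo $L_i$. Since $|L_i|=|F_i/V_p|$, we deduce from \eqref{eq:entropy} that
\[\E_y\HH(Y_{i,y}\mid Y_{i,y}\bmod V_p)\leq2\e_i,\qquad\E_y\HH(Y_{i,y}\bmod V_p)\geq\log|F_i/V_p|-4\e_i.\]
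Let $X_p$ denote the components of $\pi X$, and $X_{<p}$ the components at the primes treated before $p$. By the chain rule, \eqref{eq:nonfinal}, and the fact that conditioning reduces entropy,
\begin{align*}
\HH(\pi X\bmod V)&\geq\sum_p\HH(X_p\bmod V_p\mid X_{<p})\geq\log|M/V|-O(\kappa),\\
\HH(\pi X\mid\pi X\bmod V'')&\leq\sum_p\HH(X_p\mid X_p\bmod V''_p,\,X_{<p})\ll\kappa.
\end{align*}
We also have $|\pi(2B-2B)\cap V''|\cdot|\pi(B)\bmod V''|\leq|\pi(3B-2B)|$. Lemma \ref{lem:cover} (3) therefore shows that
\begin{equation}
\label{eq:graph}
|\pi(B')\bmod V|\geq K^{-O(1)}|M/V|,\qquad|\pi(2B-2B)\cap V''|\leq K^{O(1)}.
\end{equation}

We claim that
\begin{equation}
\label{eq:support}
\text{if $z$ is good and $\pi z\in V$, then $\{p:(\pi z)_p\neq0\}$ is light.}
\end{equation}
All elements of $S'$ act on $V'$ in the same way, so $S'\pi z$ lies in one coset of $V''$. It is covered by $K^{O(1)}$ translates of $\pi(B-B)$, and so has $K^{O(1)}$ elements by \eqref{eq:graph}. Thus $g\pi z$ is constant on a set of $g$ of $\mu$-measure at least $K^{-O(1)}$. Whenever $(\pi z)_p\neq0$, this set lies at $p$ in a coset of the annihilator of $(\pi z)_p$, which is a proper subgroup of $R_p$. The claim follows from $(*)$.

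\smallskip
\emph{Step 4: lifting.} Call $m\in M$ \emph{admissible} if there are a tame element $u$ of the ring generated by $S'$ and a good element $z$ such that $um-\pi z\in V$ and, for all $p\in T$ outside a light set,
\[\text{$u$ acts invertibly on $V_p$}\qquad\text{and}\qquad(um-\pi z)_p=0.\]
Elements of $\pi(B')$ are admissible, with $u=1$. If $m_1,m_2$ are admissible, then so is $m_1\pm m_2$, with $u=u_1u_2$ and $z=u_2z_1\pm u_1z_2$. By \eqref{eq:support}, an admissible element of $V$ vanishes at all $p\in T$ outside a light set.

Every $x\in M/V$ has an admissible lift. Indeed, by \eqref{eq:graph}, some point of $M/V$ lies in $gx+(\pi(B')\bmod V)$ for a set of $g\in S'$ of $\mu$-measure at least $K^{-O(1)}$. Fix one member $g'$ of this set. By $(*)$, there is a member $g$ such that $u\coloneqq g-g'$ acts invertibly on $V_p$ for all $p\in T$ outside a light set. We have $ux=\pi z\bmod V$ for some $z\in B'-B'$, so any lift $m$ of $x$ satisfies $um-\pi z\in V$. Wherever $u$ is invertible on $V_p$, we can make $(um-\pi z)_p$ vanish by adding an element of $V_p$ to $m$.

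\smallskip
\emph{Step 5: linearity.} Choose an admissible lift $\phi(x)$ of each $x\in M/V$, with components $\phi_p(x)\in M_p$. For $z\in R$, let $\widetilde{z}$ denote its image in $M/V$. For all $x,y\in M/V$ and $b\in B'$, the elements
\begin{equation}
\label{eq:defects}
\phi(x)+\phi(y)-\phi(x+y)\qquad\text{and}\qquad\pi b+\phi(y)-\phi(\widetilde{b}+y)
\end{equation}
are admissible and lie in $V$. Each therefore vanishes at all $p\in T$ outside a light set.

Averaging the first of these statements over $x$ and $y$, we find a set $T'\subset T$, with $T\setminus T'$ light, such that $\phi_p$ satisfies the hypothesis of Lemma \ref{lem:BLR} for all $p\in T'$. Let $\sigma_p:M/V\to M_p$ be the resulting homomorphism. The additive map $z\mapsto(\pi z)_p-\sigma_p(\widetilde{z})$ takes values in a $p$-group, so it factors through $R_p$. It is nonzero because $V_p\neq0$. Its kernel $W_p\subset R_p$ is thus a proper subgroup.

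If $b\in B'$, $p\in T'$, and $b_p\notin W_p$, then the second element in \eqref{eq:defects} is nonzero at $p$ for more than $2/3$ of all $y$. Averaging over $y$, we see that $\{p\in T':b_p\notin W_p\}$ is light for every $b\in B'$. On the other hand, $(*)$ gives some $b\in B'$ for which $\{p\in T':b_p\in W_p\}$ is light. So $T'$ is light, and hence so is $T$.
\end{proof}

For an additive character $\psi$, let $R_{\psi}$ denote the quotient of $R$ by the largest ideal on which $\psi$ is trivial.

\begin{proposition}
\label{prop:decay}
There is an absolute constant $C_2$ such that, under \eqref{eq:hyp}, every additive character satisfies $|\E_G\psi|\leq2|R_{\psi}|^{-\exp(-C_2/\gamma)}$.
\end{proposition}

\begin{proof}
We may assume that $R=R_{\psi}$ and that $\log|R|\geq e^{C_2/\gamma}\log2$. Let $K=|R|^{c\gamma}$, where the absolute constant $c>0$ is so small that the conclusion of Proposition \ref{prop:flat} implies $\|\nu\|_2^2\leq|R|^{-3/4}$. By \eqref{eq:hyp}, each prime divides $|R|$ at most $1/(2\gamma)$ times. Separating the primes below $\sqrt{\log|R|}$, we obtain
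\[\Omega(|R|)\leq\frac{\sqrt{\log|R|}}{2\gamma}+\frac{2\log|R|}{\log\log|R|}.\]
So $K$ meets the requirements of Proposition \ref{prop:flat} if $C_2$ is large.

Let $\nu_0$ be the convolution of $\mu$ with its reflection, and let $\nu_{j+1}\coloneqq\nu_j*\nu_j$. These measures are symmetric, $G$-invariant, and $\gamma$-spread. As $|R|^{-1/2}\leq\|\nu_j\|_2\leq1$, there is some $j\leq1/(2c\gamma)$ with $\|\nu_{j+1}\|_2\geq\|\nu_j\|_2/K$. Then $\nu\coloneqq\nu_j$ satisfies $\|\nu\|_2^2\leq|R|^{-3/4}$.

Put $k=2^j$ and $\widehat{\mu}(x)\coloneqq\sum_y\mu(y)\psi(xy)$. We have $\widehat{\nu}=|\widehat{\mu}|^{2k}$, and $\widehat{\mu}(g)=\widehat{\mu}(1)$ for $g\in G$. Thus
\[\sum_x\nu(x)\widehat{\mu}(x)=\sum_y\mu(y)\widehat{\nu}(y)=|\widehat{\mu}(1)|^{2k}.\]
The pairing $\psi(xy)$ is perfect, so H\"older's inequality and Parseval's identity give
\[|\widehat{\mu}(1)|^{4k^2}\leq\sum_x\nu(x)\widehat{\nu}(x)\leq|R|^{1/2}\|\nu\|_2^2\leq|R|^{-1/4}.\qedhere\]
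\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for commutative rings]
Let $\e\coloneqq|\E_G\psi|$, and suppose that \eqref{eq:main} fails. Then $2\leq2/\e<N^{\exp(-C/\delta)}$, and in particular $\log N>e^{C/\delta}\log2$. Put
\[s\coloneqq\lceil4r/\delta\rceil,\qquad n\coloneqq2rs\ll1/\delta.\]
We call a number \emph{small} if it is at most $(2/\e)^{e^{O(n)}}$. Implied constants will not depend on $C$, so small numbers are at most $N^{\delta/4}$ once $C$ is large.

We repeatedly \emph{pass to a subgroup} $G'$, by which we mean the following. Choose a coset $aG'$ on which the mean of $\psi$ has modulus at least $\e$. Replace $G$ by $G'$, $\psi$ by $x\mapsto\psi(ax)$, and $R$ by the subring $\Z[G']$ spanned by $G'$. Then replace $R$ by $R_{\psi}$ and $G$ by its image. It suffices to reach a constant character through passages whose indices have product at most $N^{\delta}$.

\smallskip
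\emph{Step 1: high prime powers.} Let $\prod_pp^{v_p}$ be the characteristic of $R$, and let $q_0\coloneqq\prod_pp^{\lfloor v_p/s\rfloor}$. We pass to $G\cap(1+q_0R)$, which has index at most $q_0^r\leq N^{\delta/4}$. Call $p$ \emph{deep} if $v_p\geq s$, and \emph{shallow} otherwise. If $p$ is deep, then every product of $n$ elements $g-1$ with $g\in G$ now vanishes in $R_p$. If $p$ is shallow, then $|R_p|\leq p^n$, so the radical $J_p$ of $R_p$ satisfies $J_p^n=0$. These properties survive further passages.

\smallskip
\emph{Step 2: spreading.} For a subgroup $G'$, let $\dim_pG'\in[0,r]$ be the dimension of the affine span of its image in $R_p/J_p$. We pass to a subgroup that minimises $[G:G']\prod_p|R_p|^{(\dim_pG')/n}$. Its index is at most $N^{r/n}\leq N^{\delta/4}$. By minimality, every subgroup $G'$ of the new group $G$ satisfies
\begin{equation}
\label{eq:regular}
[G:G']\geq\prod_{p\,:\,\dim_pG'<\dim_pG}|R_p|^{1/n}.
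\end{equation}
The accompanying change of ring does no harm, since equal affine spans remain equal and $|R_p|$ does not increase.

Write $R=R'\times R''$, where $R'$ is the product of those local factors in whose residue field $G$ has nontrivial image. All primes dividing $|R'|$ are shallow, and every product of $n$ elements $g-1$ vanishes in $R''$. We claim that \eqref{eq:hyp} holds for the image of $G$ in $R'$, with $\gamma\coloneqq4^{-r}/(2n)$. The second condition there is clear.

For the first, let $p$ divide $|R'|$, and map $G$ to $A_p\coloneqq R'/pR'\times\F_p$ by $g\mapsto(g,1)$. The elements $g-1$ span an ideal of $R'$ that lies in no maximal ideal, so $G$ spans $A_p$. We show that a subgroup $G'$ also spans $A_p$ if $p\nmid[G:G']$ and $\dim_pG'=\dim_pG$. By Maschke's theorem, the parts of $G'$ and $G$ of order prime to $p$ span reduced subalgebras of $A_p$. These are nested and have the same image modulo the radical, so they coincide. Moreover, $G'$ contains the Sylow $p$-subgroup of $G$. Hence $G'$ and $G$ have the same span.

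Thus each prime at which $G'$ fails to span either divides $[G:G']$ or occurs in \eqref{eq:regular}. As $p\geq|R'_p|^{1/n}$, the hypothesis of Lemma \ref{lem:escape} holds with weights $(\log|R'_p|)/(2n)$. A coset of a proper subgroup of $R'_p$ is sent by $x\mapsto(x,1)$ into a proper subspace of $A_p$, and the claim follows.

\smallskip
\emph{Step 3: the bound $|R'|\leq N^{\delta/4}$.} Let $g_1,\ldots,g_n$ be independent and uniform in $G$, and let $z\coloneqq(g_1-1)\cdots(g_n-1)$, which vanishes in $R''$. The character $x\mapsto\psi(zx)$ factors through $R'$. Since $R=R_{\psi}$, the largest ideal on which it is trivial is the annihilator of $z$, of index $|zR|$. Applying Cauchy--Schwarz $n$ times and then Proposition \ref{prop:decay}, we get
\begin{equation}
\label{eq:difference}
\e^{2^n}\leq\E_z|\E_{g\in G}\psi(zg)|\leq\E_z\min\{1,2|zR|^{-\eta}\},\qquad\eta\coloneqq\exp(-C_2/\gamma).
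\end{equation}

For each $p$ dividing $|R'|$, select the largest of the at most $r$ local factors of $R'_p$. Let $T_j$ be the set of $p$ for which $g_1-1,\ldots,g_j-1$ are units in this factor, and let $P_j\coloneqq\prod_{p\in T_j}|R'_p|$. Then $P_0=|R'|$ and $|zR|\geq P_n^{1/r}$. Given $g_1,\ldots,g_{j-1}$, the claim in Step 2 and a union bound over the subsets of $T_{j-1}$ show that
\[\Pr\bigl(P_j<P_{j-1}^{1/2}\bigr)\leq2\tau(P_{j-1})^2P_{j-1}^{-\gamma/2}.\]
Suppose that $|R'|>N^{\delta/4}$, and put $P_*\coloneqq N^{\delta/2^{n+2}}$. If $C$ is large, then by \eqref{eq:divisor} this probability is at most $2P_*^{-\gamma/4}$ whenever $P_{j-1}\geq P_*$. So \eqref{eq:difference} yields
\[\e^{2^n}\leq2P_*^{-\eta/r}+2nP_*^{-\gamma/4}.\]
Therefore $\e\leq2N^{-\exp(-O(1/\delta))}$, which is a contradiction for large $C$.

\smallskip
\emph{Step 4: the unipotent case.} We pass to the kernel of $G\to(R')^{\times}$, which has index at most $N^{\delta/4}$. Now every product of $n$ elements $g-1$ vanishes in $R$, so $\psi$ has degree at most $n$ on $G$. By Lemma \ref{lem:Weyl}, it is constant on a coset of $G^Q$ for some small $Q$.

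It remains to bound $[G:G^Q]$. The group $G$ lies in the product of the $p$-groups $1+J_p$. For $a\geq2$ we have $(1+p^ax)^p\equiv1+p^{a+1}x\pmod{p^{a+2}}$, so every element of $1+p^3R_p$ is a $p$-th power in $1+J_p$, by successive approximation. As $|R_p/p^3R_p|\leq p^{3r}$, the group $1+J_p$ is generated by $3r$ elements. The same is then true of $G$, and $[G:G^Q]\leq Q^{3r}$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:special}]
For (1), take $R=\Z/q\Z$ and note that $x\mapsto e(ax/q)$ is injective. For the other parts, apply Theorem \ref{thm:main} with $N=q^r$ and with $\delta/r$ in place of $\delta$. In (2), take $G=\{(h^{k_1},\ldots,h^{k_r}):h\in H\}$ in $(\Z/q\Z)^r$. In (3), take $G=\langle t\rangle$ in $(\Z/q\Z)[t]/(t^r-c_{r-1}t^{r-1}-\cdots-c_0)$, with the character determined by $\psi(t^j)=e(x_j/q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
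Let $\eta=\exp(-C'/\delta)$ with $C'$ a large absolute constant. We may assume that $q^{\eta}\geq2$. Take integers $m_1,m_2$ with $0<\max\{|m_1|,|m_2|\}\leq q^{\eta/3}$. We apply Theorem \ref{thm:main} to
\[G=\{(h,\overline{h}):h\in H_q\}\subset(\Z/q\Z)^2,\qquad\psi(x_1,x_2)=e\left(\frac{m_1ax_1+m_2\overline{a}x_2}{q}\right),\]
with $N=q^2$ and with $\delta/4$ in place of $\delta$.

Suppose that the second alternative holds. Then $\alpha h+\beta\overline{h}$ is constant modulo $q$ on a subgroup $H'\subset H_q$ of index at most $q^{\delta/2}$, where $\alpha,\beta$ are unit multiples of $m_1,m_2$. For $h\in H'$, comparing the values at $1$, $h$, and $h^2$ gives
\[\alpha(h-1)+\beta(\overline{h}-1)\equiv\alpha(h-1)h+\beta(\overline{h}-1)\overline{h}\equiv0\pmod q.\]
Eliminating each term in turn, we find that $\alpha(h^2-1)^2\equiv\beta(h^2-1)^2\equiv0\pmod q$. Hence $h^2\equiv1\pmod{(q/m)^{\flat}}$, where $m\coloneqq(m_1,m_2,q)$. Since $q^{\flat}/(q/m)^{\flat}\leq m$, the group $H'$ occupies at most $2^{\omega(q)+1}m$ classes modulo $q^{\flat}$. So $H_q$ occupies at most $2\tau(q)q^{\delta/2+\eta/3}$ classes, which is less than $q^{\delta}$ by \eqref{eq:divisor}. This contradicts the hypothesis.

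All of these Fourier coefficients of $\mu_{aH_q}$ therefore have modulus at most $2q^{-\eta}$. By the Erd\H{o}s--Tur\'an--Koksma inequality, the discrepancy with respect to boxes is $O(q^{-\eta/3})$. The ball discrepancy is bounded by a constant multiple of the square root of the box discrepancy \cite[Chapter 2, Theorem 1.6]{KN74}, which proves (1).

For (2), take $\delta=2C/\log\log q$. The kernel of reduction modulo $q^{\flat}$ has order $q/q^{\flat}$, which is $1$ for squarefree $q$ and is always at most $\sqrt q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
If $d\equiv1\pmod{q^{\flat}}$, then $(d-1)^2\equiv0\pmod q$, and so $d+\overline{d}\equiv2\pmod q$. This proves (1).

For (2), let $q$ be the product of the primes $p\equiv1\pmod3$ in $(y,2y]$, and let $H_q\coloneqq\{h:h^6=1\}$. Then $|H_q|=6^{\omega(q)}$, and $\omega(q)\sim\log q/\log\log q$ as $y\to\infty$. Let $\zeta_p$ have order $3$ modulo $p$. By Dirichlet's principle, there is a nonzero residue $b_p$ such that $b_p$ and $b_p\zeta_p$ have representatives of size $O(\sqrt p)$. As $\zeta_p^2=-1-\zeta_p$, the same holds for all six residues $\pm b_p\zeta_p^j$. Choose $a$ with $a/q\equiv\sum_{p\mid q}b_p/p\pmod1$. Then $(a,q)=1$ and
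\[\frac{1}{|H_q|}\sum_{h\in H_q}e\left(\frac{ah}{q}\right)=\prod_{p\mid q}\frac13\sum_{j=0}^{2}\cos\frac{2\pi b_p\zeta_p^j}{p}=\prod_{p\mid q}\left(1+O\left(\frac1p\right)\right)=1+O\left(\frac{1}{\log y}\right).\qedhere\]
\end{proof}

\section{Generalisation to Noncommutative Rings}
\label{sec:general}

We use the following theorem of Larsen and Pink \cite[Theorem 0.2]{LP11}. Every subgroup $\Gamma$ of $\GL_r(\F_p)$ has normal subgroups $\Gamma_1\supset\Gamma_2\supset\Gamma_3$ such that $[\Gamma:\Gamma_1]\ll_r1$, the quotient $\Gamma_1/\Gamma_2$ is a possibly empty product of simple groups of Lie type in characteristic $p$, the quotient $\Gamma_2/\Gamma_3$ is abelian, and $\Gamma_3$ is a $p$-group.

\begin{proof}[Proof of Theorem \ref{thm:main} in general]
We keep the notation of the commutative case, with ideals now two-sided, and carry out Step 1 as before. Call a unit $u$ \emph{unipotent} if $u-1$ is nilpotent, or equivalently if each $u_p$ has order a power of $p$. After Step 1, every unipotent $u\in G$ satisfies $(u-1)^n=0$.

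Next we pass to a subgroup that minimises $[G:G']\,|\Z[G']|^{1/n}$, whose index is at most $N^{1/n}\leq N^{\delta/8}$. Afterwards, $[G:G']\geq[R:\Z[G']]^{1/n}$ for all subgroups $G'$. We claim that
\begin{equation}
\label{eq:order}
\begin{gathered}
\text{an additive character $\chi$ that equals $1$ on a proportion $\alpha>0$ of $G$}\\
\text{has order at most $(2/\alpha)^{e^{O(n)}}$.}
\end{gathered}
\end{equation}

Write $\chi=\chi_1\chi_2$, where the orders $k_1,k_2$ of $\chi_1,\chi_2$ are composed of shallow and of deep primes respectively. Each factor equals $1$ wherever $\chi$ does. Let $P$ be the product of the primes dividing $k_1$. Lemma \ref{lem:escape}, with $A_p=R/pR$ and weights $(\log p)/n$, gives $\alpha\leq2\tau(P)P^{-4^{-r}/n}$. Since $k_1\leq P^n$, the required bound for $k_1$ follows from \eqref{eq:divisor}.

The image of $G$ in $\prod_{p\text{ deep}}R_p$ is the product of its projections, because these are $p$-groups for distinct $p$. Each projection spans $R_p$. By Nakayama's lemma, there are thus $h_1,\ldots,h_r\in G$ whose images generate the additive group of this ring. For some $g\in G$, the function
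\[f(t_1,\ldots,t_r)\coloneqq\chi_2(gh_1^{t_1}\cdots h_r^{t_r})\]
on $(\Z/|G|\Z)^r$ equals $1$ with probability at least $\alpha$. By the binomial theorem, it has degree at most $rn$, and its values generate the group of $k_2$-th roots of unity. By orthogonality, $|\E f^j|\geq\alpha/2$ for at least $\alpha k_2/2$ residues $j$ modulo $k_2$. For each such $j$, Lemma \ref{lem:Weyl} gives $k_2\mid jQ$ for some $Q\leq Q_0\coloneqq(2/\alpha)^{e^{O(n)}}$. At most $Q_0^2$ residues have this property, so $k_2\leq2Q_0^2/\alpha$. This proves \eqref{eq:order}.

Now let $u\in G$ be unipotent. For a proportion at least $\e/2$ of the pairs $(a,b)\in G^2$, we have $|\E_t\psi(au^tb)|\geq\e/2$. By Lemma \ref{lem:Weyl} and the pigeonhole principle, there is a small $Q_1$ such that $\psi(Q_1a(u-1)b)=1$ for a proportion of pairs whose reciprocal is small. We apply \eqref{eq:order} in the variable $b$ and use the pigeonhole principle again. This gives a small $Q_2$ such that the additive group
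\[W\coloneqq\{x\in R:\psi\text{ is trivial on }Q_2x(u-1)R\}\]
contains a proportion of $G$ whose reciprocal is small. By \eqref{eq:order} once more, $R/W$ has small exponent $Q_3$. So $\psi$ is trivial on the ideal generated by $Q_2Q_3(u-1)$, and this element is therefore $0$. Thus $u-1$ has small additive order.

The primary components of a unipotent element are powers of it, so components of different unipotent elements may be recombined within $G$. Hence a single small integer $Q_*$ annihilates $u-1$ for every unipotent $u\in G$. The ideal $I$ generated by all of these elements $u-1$ satisfies $|I|\leq Q_*^r$.

Let $\Gamma^{(p)}$ be the image of $G$ in $(R/pR)^{\times}$, which embeds in $\GL_r(\F_p)$. Suppose that $p$ is large in terms of $r$ and that $\Gamma^{(p)}$ has a composition factor $\Sigma$ of Lie type in characteristic $p$. For $p>7$, the group $\Sigma$ is not of Lie type in any other characteristic. By the theorem of Larsen and Pink, it is not a composition factor of the image of $G$ in $R_{p'}^{\times}$ for any $p'\neq p$, nor therefore of the image in $\prod_{p'\neq p}R_{p'}^{\times}$. So it is a composition factor of the kernel of the latter map. This kernel then contains an element of order $p$, which is unipotent, and hence $p\mid Q_*$.

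For each large $p\nmid Q_*$, the group $\Gamma^{(p)}$ thus has a subgroup of index $O(1)$ whose commutator subgroup is a $p$-group. For the other primes, we take the trivial subgroup. The intersection $G'$ of the preimages of these subgroups has index at most $e^{O(\omega(|R|))}Q_*^r$, and all of its commutators are unipotent. Consequently, conjugation by $G'$ moves each of $r$ additive generators of $\Z[G']$ by an element of $I$, and the centre of $G'$ has index at most $|I|^r$ in $G'$.

By \eqref{eq:divisor}, this centre has index at most $N^{\delta/8}N^{\delta/4}$ in $G$ when $C$ is large. We pass to it and apply the commutative case with $\delta/4$ in place of $\delta$. The product of all the indices is at most $N^{\delta}$.
\end{proof}

\end{document}
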